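\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\uM}{\underline M}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sing}{Sing}

\title[Hermitian-Yang-Mills connections on collapsing fibrations]{Hermitian-Yang-Mills connections on collapsing Calabi-Yau manifolds with arbitrary fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\to B$ be a fibration of a projective Calabi-Yau manifold, with Ricci-flat metrics collapsing the fibers, and let $V$ be a bundle which is stable for these metrics. When $B$ is a curve, we determine the behavior of the Hermitian-Yang-Mills connections on every smooth fiber, in any dimension and rank. They converge on a fiber exactly when $V$ is semistable there, and the limit is the connection on the graded sheaf, which may be reducible and singular. The energy lost at an unstable fiber is computed by Langton's semistable reduction. We also prove a compactness theorem for sequences with varying holomorphic structure, which applies to $K3$ fibered threefolds, and a convergence theorem over bases of any dimension.
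\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the adiabatic limit of Hermitian-Yang-Mills (HYM) connections on a fibered Calabi-Yau manifold. The limit of the metrics is known. After work of Gross-Wilson \cite{GW}, Tosatti \cite{To} and Gross-Tosatti-Zhang \cite{GTZ}, Hein-Tosatti \cite{HT} proved that the Ricci-flat metrics collapse smoothly away from the singular fibers, whatever the fibers are. The connections are expected to degenerate to a holomorphic family of HYM connections on the fibers. For torus fibers this is part of a conjecture of Fukaya \cite[Conjecture 5.5]{Fuk}, and for $K3$ fibers it is the adiabatic picture of Donaldson and Thomas \cite{DT,Th}.

Datar and Jacob \cite{DJ} treated a fixed bundle on an elliptic $K3$ surface. They proved subsequential convergence away from finitely many fibers, and identified the limit where the bundle restricts to a sum of distinct line bundles. They also raised the question of whether the holomorphic structure determines the fibers at which bubbling occurs. For general fibers there are two obstacles. The moduli space of HYM connections on a fiber is singular, and if the fiber has dimension at least two it is not compact, so bubbling can occur in every fiber at once. We prove convergence in the presence of both phenomena, and answer the question of \cite{DJ} for projective fibrations over a curve.

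We work in the following setting. Let $X$ be a projective manifold of dimension $n=m+k$, with $m,k\geq1$. Let $L$ be an ample line bundle and $\omega_X\in c_1(L)$ a K\"ahler form. Let $f:X\to B$ be a surjective morphism with connected fibers onto a normal projective variety of dimension $m$, with Fubini-Study form $\omega_B$. Write $B^\circ$ for the set of smooth points of $B$ over which $f$ is a submersion, $X_b$ for a fiber, and $\cE_b$ for the restriction of a sheaf $\cE$ to $X_b$. We allow two choices of $\omega_t$:
\begin{itemize}
\item $c_1(X)=0$, and $\omega_t$ is the Ricci-flat metric in the class $[f^*\omega_B+t\omega_X]$;
\item $X$ is arbitrary, and $\omega_t=f^*\omega_B+t\omega_X$.
\end{itemize}
In both cases $\omega_t=f^*\chi_t+t\eta_t$ over $B^\circ$, where $\eta_t$ converges to a closed form $\eta$ which is K\"ahler on the fibers (Section \ref{metrics}). Stability always means slope stability, and on a fiber it refers to $L$.

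Let $V$ be a holomorphic bundle of rank $r$. We fix a metric on $\det V$ and consider metrics $H$ on $V$ which induce it. Let $R=R(H)$ be $\frac{\sqrt{-1}}{2\pi}$ times the trace free part of the curvature. We call $H$, and its Chern connection, HYM if $\Lambda R=0$. Up to a conformal change this is the usual equation, so a stable bundle has a unique HYM metric \cite{D1,D2,UY}. The form
\[
D(H)=-\tr(R\wedge R)\qquad\text{represents}\qquad \Delta(V)=2c_2(V)-\tfrac{r-1}{r}c_1(V)^2 .
\]
If $H_t$ is HYM for $\omega_t$, with connection $\Xi_t$, we define a closed $(1,1)$-form on $B^\circ$ by
\[
T_t=f_*\big(D(H_t)\wedge\eta_t^{k-1}\big).
\]
It measures the Yang-Mills energy in excess of the topological energy of the fibers (Lemma \ref{trace}). When $X$ is a surface, it is the push-forward of the Yang-Mills energy.

For a semistable sheaf $E$ on $X_b$, let $\Gr(E)$ be the graded sheaf of a Jordan-H\"older filtration. By Bando-Siu \cite{BS}, the reflexive sheaf $\Gr(E)^{**}$ has a HYM connection of finite energy with respect to $\eta|_{X_b}$. It is unique up to isomorphism, and we denote it by $A(E)$. We say that connections on $X_b$ \emph{converge in the sense of Uhlenbeck} to $A_\infty$ if every subsequence has a further subsequence converging smoothly to $A_\infty$, modulo unitary gauge transformations, outside a closed set of finite $(2k-4)$-dimensional Hausdorff measure. When $k=1$ this set is required to be empty.

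\begin{thm}\label{main}
Let $B$ be a curve, let $V$ be $\omega_t$-stable for all small $t$, and let $b\in B^\circ$.
\begin{enumerate}
\item If $V_b$ is semistable, then $\Xi_t|_{X_b}\to A(V_b)$ as $t\to0$. The convergence is smooth, modulo unitary gauge transformations, outside the algebraic set $Z_b\subset X_b$ where $\Gr(V_b)$ is not locally free.
\item If $V_b$ is unstable, then no sequence $\Xi_{t_i}|_{X_b}$ converges in the sense of Uhlenbeck to a HYM connection of finite energy.
\item There are finitely many unstable fibers, and as measures on $B^\circ$,
\[
T_t\longrightarrow T_\infty+\sum_{V_b\ \mathrm{unstable}}\nu_b\,\delta_b,\qquad
\nu_b=2\sum_j\rk(Q_j)\big(\mu(V_b)-\mu(Q_j)\big)>0 .
\]
Here $T_\infty$ has no atoms, $\mu$ is the slope, and the $Q_j$ are the destabilizing quotients used in Langton's semistable reduction of $V$ at $b$.
\end{enumerate}
\end{thm}

No subsequences are needed, and no semistable fiber is excluded. For example, if $X_b$ is a $K3$ surface and $V_b$ is an extension $0\to\cO\to V_b\to\mathcal I_Z\to0$, then the connections converge to the trivial connection away from the points of $Z$.

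The conjectures above concern arbitrary sequences of connections, so we next let the holomorphic structure vary.

\begin{thm}\label{sequences}
Let $B$ be a curve and $t_i\to0$. Let $V_i$ be $\omega_{t_i}$-stable bundles with the same rank, Chern classes and determinant, and let $\Xi_i$ be their HYM connections. After passing to a subsequence, there are a torsion free sheaf $\cE$ on $X$ and a finite set $S\supset B\setminus B^\circ$ with the following properties. For every $b\notin S$, the sheaf $\cE_b$ is torsion free and semistable, and $\Xi_i|_{X_b}$ converges in the sense of Uhlenbeck to $A(\cE_b)$. Over the open set where $\cE_b$ is locally free and stable, $\Xi_i$ converges smoothly on the total space, modulo gauge.
\end{thm}

Thus one subsequence works for all fibers, and the limits form an algebraic family.

\begin{cor}\label{K3}
Let $X\to\mathbb P^1$ be a projective Calabi-Yau threefold fibered by $K3$ surfaces, with collapsing Ricci-flat metrics $\omega_{t_i}$. Let $\Xi_i$ be irreducible HYM connections of fixed topological type and determinant. Then there are a subsequence and a finite set $S\subset\mathbb P^1$ such that, on every fiber over $\mathbb P^1\setminus S$, the connections converge in the sense of Uhlenbeck to a smooth instanton. If one of these instantons is irreducible and has the full charge, then $\Xi_i$ converges smoothly away from finitely many fibers, and the limit is a holomorphic section of the family of instanton moduli spaces.
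\end{cor}

Over a base of higher dimension we have the following.

\begin{thm}\label{anybase}
Let $B$ have any dimension, and let $V$ be $\omega_t$-stable for all small $t$. The set $B^{ss}\subset B^\circ$ where $V_b$ is semistable is Zariski open and nonempty, and the following hold.
\begin{enumerate}
\item On $B^{ss}$, the forms $T_t$ converge to a current with continuous local potentials.
\item If $\sum t_i<\infty$, then for almost every $b\in B^{ss}$ we have $\Xi_{t_i}|_{X_b}\to A(V_b)$ in $L^2_{loc}(X_b\setminus Z_b)$, modulo gauge.
\item Over the open set where $V_b$ is stable, $H_t$ converges smoothly to the metric which is HYM on each fiber.
\end{enumerate}
\end{thm}

The proofs use no local model for the moduli space. Instead we study one function on the base, the Donaldson functional $u_t(b)$ of $H_t|_{X_b}$. The HYM equation makes $u_t$ subharmonic up to controlled errors, and its Laplacian is the excess energy. The main step is Theorem \ref{PS}. It says that any metric on a fiber with small mean curvature in $L^2$ nearly minimizes the Donaldson functional, uniformly as the fiber and the holomorphic structure vary, and even if the bundles degenerate to a singular sheaf. This replaces the gauge fixing theorem of \cite{DJ}. A De Giorgi iteration then shows that $u_t$ converges to the infimum of the functional. That infimum is continuous at semistable fibers, so no energy concentrates there. At unstable fibers its Laplacian has an atom of mass $\nu_b$.

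We now compare with earlier work. Adiabatic limits with Riemann surface fibers were studied by Dostoglou-Salamon \cite{DS}, Chen \cite{C1} and Nishinou \cite{Ni}, and Chen \cite{C2} also considered products of Calabi-Yau surfaces. On elliptic $K3$ surfaces, Datar-Jacob-Zhang \cite{DJZ} allow varying holomorphic structures, under a non-degeneracy assumption on the spectral covers. Fu \cite{Fu} and Fu-Zhang \cite{FZ} give precise asymptotics for a class of rank two bundles on a product of elliptic curves. For submersions, Sektnan-Tipler \cite{ST} and Lam \cite{Lam} construct HYM connections in adiabatic classes by perturbation, respectively for pullback bundles and from solutions of a family Hermite-Einstein equation. Our theorems need no assumption on the type of the fibers, on the singular fibers, or on the regularity of the limit.

Several ideas are taken from elsewhere. Comparing the Donaldson functional with its restriction to a curve, and expressing it on a curve as a determinant, are due to Donaldson \cite{D1,D2}. Uhlenbeck limits are identified through curves in \cite{Li,GSTW}. The fiberwise Donaldson functional of a family of bundles appears in Teleman \cite{Te}. Lemma \ref{walls} adapts Friedman's suitable polarizations \cite{Fr}.

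We should also say what is not proved. Where the limit is reducible or singular, we obtain convergence on the fibers, but not the bound on the full curvature which \cite{DJZ} obtains in its setting. When $m>1$ we do not treat every strictly semistable fiber. We make no claim at the singular fibers of $f$.

Section \ref{metrics} collects what we need about the metrics, and Section \ref{bundles} does the same for bundles. Theorem \ref{PS} is proved in Section \ref{functional}. Bubbling is analyzed in Section \ref{bubbling}, and the proofs are completed in Section \ref{convergence}.

\section{Collapsing K\"ahler metrics}\label{metrics}

Throughout, $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and $X_U=f^{-1}(U)$. Write $\omega_t=f^*\omega_B+t\omega_X+dd^c\Phi_t$ with $\sup\Phi_t=0$, and let $\bar\Phi_t$ be the average of $\Phi_t$ over the fibers with respect to $\omega_X^k$. Over $B^\circ$ set
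\[
G_t=\Phi_t-f^*\bar\Phi_t,\qquad \chi_t=\omega_B+dd^c\bar\Phi_t,\qquad \eta_t=\omega_X+t^{-1}dd^cG_t ,
\]
so that $\omega_t=f^*\chi_t+t\eta_t$.

\begin{prop}\label{metricprop}
Over compact subsets of $B^\circ$, the forms $\chi_t$ and $\eta_t$ converge smoothly to limits $\chi$ and $\eta$. The form $\chi$ is K\"ahler, $\eta$ is K\"ahler on the fibers, and $\int_{B^\circ}\chi^m=\int_B\omega_B^m$.
\end{prop}

\begin{proof}
Only the Ricci-flat case needs an argument. We work over a compact subset of $B^\circ$. By \cite[Theorem A]{HT}, $\Phi_t$ converges smoothly to a function pulled back from the base, and $\chi$ is K\"ahler. By \cite{To}, $\omega_t$ is uniformly equivalent to $f^*\omega_B+t\omega_X$. So on each fiber $G_t$ has mean zero and Laplacian $O(t)$, which gives $G_t=O(t)$. By interpolation, $G_t=O(t^{1-\epsilon})$ in every $C^j$ norm, for every $\epsilon>0$.

Write $\omega_t$ as a block matrix in holomorphic coordinates in which $f$ is a projection. In every $C^j$ norm the base block converges to $\chi$, the off-diagonal blocks are $O(t^{1-\epsilon})$, and the inverse of the fiber block is $O(t^{-1-\epsilon})$. Hence the Schur complement of the fiber block converges smoothly to $\chi$. Now $t^{-k}\omega_t^n$ is a fixed volume form times a constant with a positive limit. It follows that the fiber volume forms $\eta_t^k$ converge to a positive limit, smoothly on the total space. The normalized solution of Calabi's problem depends smoothly on the fiber and the volume form, so $t^{-1}G_t$ converges smoothly.

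Finally, $t^{-k}\omega_t^n\to\binom nm f^*\chi^m\wedge\eta^k$. The forms $t^{-k}\omega_t^n$ are bounded on $X$, so we may compare total integrals, which gives the last claim.
\end{proof}

The horizontal space will be the $\omega_t$-orthogonal complement of the fiber. Splitting $\eta_t=\eta_F+\eta_B$ into vertical and horizontal parts, we have the orthogonal decomposition
\[
\omega_t=t\eta_F+(f^*\chi_t+t\eta_B),
\]
with $\eta_B$ locally bounded.

We will also use dilated coordinates. Fix $b\in B^\circ$, coordinates $w$ centered at $b$, and a smooth trivialization $X_U\cong U\times X_b$. Put $w=\sqrt t\,z$. By Proposition \ref{metricprop}, the metrics $t^{-1}\omega_t$, the complex structures and the horizontal spaces converge smoothly on compact sets to those of the product of a flat $\mathbb C^m$ with $(X_b,\eta)$.

\section{Holomorphic bundles over fibered manifolds}\label{bundles}

We begin with two consequences of Chern-Weil theory. Choose a coframe consisting of vertical forms $\theta^a$, unitary for $\eta_F$, and horizontal forms $\theta^\alpha$, unitary for $\chi_t$. Write $R=\sum R_{p\bar q}\sqrt{-1}\theta^p\wedge\bar\theta^q$, and set
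\[
|R_F|^2=\sum|R_{a\bar a'}|^2,\quad |R_M|^2=\sum|R_{a\bar\alpha}|^2,\quad |R_B|^2=\sum|R_{\alpha\bar\alpha'}|^2,\quad \Theta=\sum R_{a\bar a}.
\]
Thus $\Theta$ is the mean curvature of the restriction to a fiber. We write $\|\cdot\|$ for the $L^2$ norm on a fiber with respect to $\eta_t^k$; it is a function on $B^\circ$. With $\varepsilon_p=\sqrt{-1}\theta^p\wedge\bar\theta^p$, we have for $p\neq q$
\begin{equation}\label{pointwise}
D\wedge\prod_{l\neq p,q}\varepsilon_l=2\big(|R_{p\bar q}|^2-\tr(R_{p\bar p}R_{q\bar q})\big)\prod_l\varepsilon_l .
\end{equation}
The same identity on a fiber gives, for every metric,
\begin{equation}\label{fiberCW}
\|R_F\|^2=\|\Theta\|^2+k(k-1)\delta,\qquad \delta=\int_{X_b}\Delta(V)\,c_1(L)^{k-2},
\end{equation}
where $\delta=0$ if $k=1$. The HYM equation for $\omega_t$ is
\begin{equation}\label{HYM}
t^{-1}\Theta+\tr_{f^*\chi_t+t\eta_B}R_B=0 .
\end{equation}
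In the next two lemmas the connections are HYM for $\omega_t$, the bundles have fixed rank and Chern classes, and $\cK\subset B^\circ$ is compact.

\begin{lem}\label{leading}
As $t\to0$, $\ \int_\cK\big(\|\Theta\|^2+t\|R_M\|^2+t^2\|R_B\|^2\big)\chi_t^m\to0$.
\end{lem}

\begin{proof}
On $X$ we have $n(n-1)D\wedge\omega_t^{n-2}=|R|^2_{\omega_t}\omega_t^n\geq0$, and
\[
\int_XD\wedge\omega_t^{n-2}=\binom{n-2}{m}t^{k-2}\delta\int_B\omega_B^m+O(t^{k-1}).
\]
The integral of $D\wedge\omega_t^{n-2}$ over $X_\cK$ is
\[
(1+O(t))\,\frac{(n-2)!}{k!\,m!}\,t^{k-2}\int_\cK\big(\|R_F\|^2+2t\|R_M\|^2+t^2\|R_B\|^2\big)\chi_t^m .
\]
By \eqref{fiberCW}, the upper limit of the integral in the statement is at most $k(k-1)\delta\,(\int_B\omega_B^m-\int_\cK\chi^m)$. By Proposition \ref{metricprop}, this can be made arbitrarily small by enlarging $\cK$.
\end{proof}

Define the excess energy density
\[
e_t=\|R_M\|^2+t^{-1}\|\Theta\|^2 .
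\]
Lemma \ref{leading} gives only $\int_\cK e_t=o(1/t)$. We will improve this to $O(1)$ in Section \ref{bubbling}.

\begin{lem}\label{trace}
On $\cK$, for small $t$,
\[
\Big|\tr_{\chi_t}T_t-\frac2k e_t\Big|\leq\frac1k e_t+C\big(1+t^3\|R_B\|^2\big).
\]
If $m=1$, the term $t^3\|R_B\|^2$ can be omitted.
\end{lem}

\begin{proof}
In $D\wedge\eta_t^{k-1}\wedge f^*\chi_t^{m-1}$ at most one factor $\eta_B$ can occur. So \eqref{pointwise} gives
\[
\tr_{\chi_t}T_t=\frac1k\int_{X_b}\Big(2|R_M|^2-2\tr\big(\Theta\,\tr_{\chi_t}R_B\big)+(\tr_{\chi_t}\eta_B)\big(|R_F|^2-|\Theta|^2\big)\Big)\eta_t^k .
\]
By \eqref{HYM}, $\tr_{\chi_t}R_B=-t^{-1}\Theta+O(t|R_B|)$. Using \eqref{fiberCW}, we get
\[
\tr_{\chi_t}T_t=\tfrac2ke_t+O\big(1+\|\Theta\|^2+t\|\Theta\|\,\|R_B\|\big),
\]
and we conclude by Cauchy-Schwarz. If $m=1$, then \eqref{HYM} also gives $t|R_B|\leq C|\Theta|$.
\end{proof}

Next we describe the algebraic limit of a sequence of bundles.

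\begin{defn}
Torsion free sheaves $V_i$ on $X$ with fixed determinant \emph{converge algebraically} to a torsion free sheaf $\cE$ if, for some line bundle $\mathcal A$, there are surjections $\mathcal A^{\oplus N}\to V_i$ which converge to a surjection $\mathcal A^{\oplus N}\to\cE$ in the classical topology of a Quot scheme.
\end{defn}

A constant sequence converges algebraically. We will always have either $m=1$ or $\cE$ locally free, so $\cE$ is flat over $B^\circ$. Let $B^{ss}\subset B^\circ$ be the set where $\cE_b$ is torsion free and semistable. These are open conditions in flat families. Hence $B^{ss}$ is Zariski open, and on a compact subset of it the sheaves $(V_i)_b$ are semistable for all large $i$. For $b\in B^{ss}$, flatness gives $\Sing\cE\cap X_b=\Sing\cE_b$, which has codimension at least two in $X_b$.

The surjections define rational maps $\gamma_i$ from $X$ to a Grassmannian, which converge locally uniformly on $X\setminus\Sing\cE$. By the seesaw theorem, we may choose the identifications $\det V_i\cong\det\cE$ to converge as well. Let $K_i$ and $K$ be the quotient metrics on $V_i$ and $\cE$, conformally rescaled to have the fixed determinant. Then
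\begin{equation}\label{Kconv}
(V_i,\bar\partial,K_i)\to(\cE,\bar\partial,K)\quad\text{smoothly on }X\setminus\Sing\cE .
\end{equation}
The form $D(K_i)$ is the pullback of a fixed form on the Grassmannian. So, if $\omega_G$ is the Pl\"ucker K\"ahler form,
\begin{equation}\label{Kmass}
\pm D(K_i)\leq C(\gamma_i^*\omega_G)^2
\end{equation}
in the sense of strong positivity. The class of $\gamma_i^*\omega_G$ is fixed. Therefore $D(K_i)$ has uniformly bounded mass on $X$ if $V_i$ is locally free. Likewise it has locally uniformly bounded mass on the smooth fibers along which $V_i$ is locally free.

\begin{lem}\label{walls}
In the setting of Theorem \ref{sequences}, a subsequence of $V_i$ converges algebraically to a sheaf $\cE$ for which $B^{ss}\neq\emptyset$. In the setting of Theorem \ref{anybase}, $B^{ss}\neq\emptyset$ for $\cE=V$.
\end{lem}

\begin{proof}
Suppose a torsion free sheaf is $\omega_t$-semistable for arbitrarily small $t$. The leading term in $t$ of the slope inequality shows that no subsheaf has larger slope on the general fiber. By the existence of relative Harder-Narasimhan filtrations \cite[Theorem 2.3.2]{HL}, its general restriction is semistable. This proves the second claim.

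Now let $m=1$ and $\ell=[f^*\omega_B]$. Since $\ell^2=0$, the $\omega_t$-degree is proportional to intersection with $(k\ell+tL)L^{k-1}$. Let $E$ be an $\omega_t$-semistable sheaf with the given Chern classes. Suppose $E'\subset E$ is a proper saturated subsheaf of the same slope, with quotient $E''$. Put
\[
\xi=\frac{c_1(E')}{\rk E'}-\frac{c_1(E'')}{\rk E''},\qquad a=\xi\ell L^{k-1},\qquad\text{so that}\qquad \xi L^k=-\frac{ka}t .
\]
Assume $a\neq0$. Then $|a|\geq r^{-2}$ and $t$ is rational. The Bogomolov inequality for the polarization $(k\ell+tL,L,\dots,L)$ \cite[Theorem 3.2]{La1} gives $\Delta(E')L^{k-1}\geq0$ and $\Delta(E'')L^{k-1}\geq0$. Since
\[
\Delta(E)=\Delta(E')+\Delta(E'')-r^{-1}\rk E'\rk E''\,\xi^2,
\]
we obtain $-\xi^2L^{k-1}\leq C$. On the other hand, $\xi-(a/\ell L^k)L$ is orthogonal to the isotropic class $\ell$ for the form $(x,y)\mapsto xyL^{k-1}$. By the Hodge index theorem its square is nonpositive, which gives $-\xi^2L^{k-1}\geq2ka^2/(t\,\ell L^k)$. Thus there is a rational $t_0>0$, depending only on the rank and Chern classes, such that $t\leq t_0$ forces $a=0$. In that case $\xi L^k=0$ too, and $E'$ has the same slope as $E$ for every $t$.

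The degrees $c_1(E')\ell L^{k-1}$ and $c_1(E')L^k$ of subsheaves are integers which are bounded above. So only finitely many slope inequalities are relevant near a given $t$. It follows that stability and semistability are both open and closed conditions on $t\in(0,t_0]$, and hence do not depend on $t$ in this interval.

In particular, for large $i$ the $V_i$ are stable, and so Gieseker stable, for the ample class $\ell+t_0L$. The Gieseker moduli space is a projective GIT quotient of an open subset of a Quot scheme \cite[Section 4.3]{HL}. By Kempf-Ness theory, a compact subset of this open set meets every closed orbit. So a subsequence converges algebraically to a Gieseker semistable sheaf $\cE$. This sheaf is $\omega_t$-semistable for all $t\leq t_0$, and the first paragraph applies.
\end{proof}

\section{The Donaldson functional on a fiber}\label{functional}

We first recall some facts from \cite{D1,D2,Si}. For metrics $K$ and $H=Ke^s$ with $\tr s=0$, the Bott-Chern form
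\[
\cB(K,H)=2\int_0^1\tr\big(sR(Ke^{\tau s})\big)d\tau\qquad\text{satisfies}\qquad dd^c\cB(K,H)=D(H)-D(K).
\]
If the determinants of $K$ and $H$ differ, we first rescale one of them conformally. On a fiber $Y$ with K\"ahler form $\eta$, the Donaldson functional is
\[
M_\eta(K,H)=\int_Y\cB(K,H)\wedge\eta^{k-1},
\]
and $M_\eta(K,H)=M_\eta(K,K')+M_\eta(K',H)$. If $\eta'=\eta+dd^c\varphi$, then
\begin{equation}\label{change}
M_{\eta'}(K,H)-M_\eta(K,H)=\int_Y\varphi\,\big(D(H)-D(K)\big)\wedge\sum_{a=0}^{k-2}\eta^a\wedge\eta'^{\,k-2-a}.
\end{equation}
The flow $H^{-1}\partial_\tau H=-\Theta$ exists for all time and decreases both $M_\eta$ and $\|\Theta\|$. Up to gauge and a constant change of time, it induces the Yang-Mills flow of the projective connection. If the bundle is semistable, then $\|\Theta\|\to0$ along the flow \cite{Ko,J}.

In this section $V_i$ converges algebraically to $\cE$, and we consider the following data:
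\begin{itemize}
\item points $b_j\to b\in B^\circ$, with fibers $Y_j=X_{b_j}$ smoothly identified with $Y=X_b$;
\item K\"ahler forms $\eta_j\in c_1(L)$ on $Y_j$, converging smoothly to $\eta|_Y$;
\item indices $i_j\to\infty$ such that $E_j=V_{i_j}|_{Y_j}$ is locally free;
\item metrics $H_j$ on $E_j$, with Chern connections $A_j$.
\end{itemize}
We write $K_j$ for the restriction of $K_{i_j}$ to $Y_j$. The goal of the section is the following theorem.

\begin{thm}\label{PS}
Suppose $b\in B^{ss}$ and $\|\Theta(H_j)\|_{L^2(\eta_j)}\to0$. Let $\eta_j'\in c_1(L)$ be any K\"ahler forms on $Y_j$ converging smoothly to a K\"ahler form $\eta'$. Then $M_{\eta'_j}(K_j,H_j)$ converges to a finite limit. Given $b$ and $\eta'$, the limit does not depend on the sequences $b_j,i_j,\eta_j,\eta_j',H_j$.
\end{thm}

The metrics $H_j$ need not be bounded in any sense, since they can diverge along a Jordan-H\"older filtration and along the bubbling set. We avoid both problems by restricting to curves, where the functional can be computed from the connections alone. First we identify the possible limits of the connections.

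\begin{lem}\label{identify}
Suppose that $A_j$ converges smoothly, modulo gauge, outside a closed set $Z$ of finite $(2k-4)$-measure, to a HYM connection $A_\infty$ of finite energy. If $b\in B^{ss}$, then $A_\infty\cong A(\cE_b)$. If $V_i=V$ is a fixed bundle and $b_j=b$, then necessarily $b\in B^{ss}$.
\end{lem}

\begin{proof}
By \cite[Theorems 2 and 3]{BS}, $A_\infty$ is the HYM connection of a polystable reflexive sheaf $E_\infty$ on $Y$. Let $C\subset Y$ be a complete intersection curve of degrees $d_1\ll\dots\ll d_{k-1}$, with $C=Y$ if $k=1$. Almost every such curve is smooth and misses $Z$. By the Mehta-Ramanathan theorem, in the form \cite[Theorem 5.2]{La1}, we may assume that the stable summands of $E_\infty$ restrict to stable bundles on $C$. Extending the equations of $C$ gives curves $C_j\subset Y_j$ converging to $C$. Then $E_j|_{C_j}$ converges smoothly to the polystable bundle $E_\infty|_C$.

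If $E_j=V_b$ for all $j$, then $V_b|_C$ is semistable by openness of semistability. Since $C$ is general, $V_b$ is semistable. This proves the second claim.

Now let $b\in B^{ss}$ and $G=\Gr(\cE_b)^{**}$. We may also assume that $C$ misses $\Sing\Gr(\cE_b)$, and that the summands of $G$ restrict to stable bundles. By \eqref{Kconv}, $E_j|_{C_j}$ converges, in other gauges, to $\cE_b|_C$, whose graded bundle is $G|_C$. Smooth convergence to a semistable bundle implies convergence in the relative moduli space of semistable bundles on these curves. This space is separated \cite[Theorem 4.3.7]{HL}, so $G|_C\cong E_\infty|_C$.

The sheaf $\mathcal Hom(G,E_\infty)$ is reflexive. For sufficiently large degrees, the Enriques-Severi lemma extends the isomorphism to a map $G\to E_\infty$. This is a generic isomorphism between reflexive sheaves of the same degree, so it is an isomorphism.
\end{proof}

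\begin{proof}[Proof of Theorem \ref{PS}]
It suffices to show that every subsequence has a further subsequence converging to a limit which depends only on $b$ and $\eta'$.

\medskip\noindent{\bf Step 1: smoothing.}
Let $H_j(\tau)$ solve the flow for $\eta_j$ with $H_j(0)=H_j$. By \eqref{fiberCW} the curvature is uniformly bounded in $L^2$. Since $|\partial_\tau M_{\eta_j'}|\leq C\|\Theta\|\,\|R\|$, replacing $H_j$ by $H_j(1)$ changes $M_{\eta_j'}$ by $o(1)$. Along the corresponding Yang-Mills flows,
\begin{equation}\label{flow}
\int_0^2\|\partial_\tau A_j\|^2d\tau\leq C\|\Theta(H_j)\|^2\to0 .
\end{equation}
We now use the compactness theorem for the Yang-Mills flow \cite[Theorems 1.1 and 1.3]{W}; see also \cite{HoT}. For flows with bounded energy satisfying \eqref{flow}, it gives a subsequence of $A_j(1)$ converging smoothly, modulo gauge, outside a closed set $Z$ of finite $(2k-4)$-measure. Here $Z$ is the set where the energy has positive density in the limit, and it is empty if $k=1$. The theorem is stated for a fixed metric, but it rests only on the monotonicity formula and $\epsilon$-regularity, whose constants are uniform for smoothly converging metrics.

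The limit is integrable, has finite energy, and satisfies $\Theta=0$. By Lemma \ref{identify} it is $A(\cE_b)$. From now on $H_j$ denotes $H_j(1)$, and $G=\Gr(\cE_b)^{**}$.

\medskip\noindent{\bf Step 2: restriction to curves.}
Fix a large $d$ and a basis of $H^0(Y,L^d)$. Extend the basis to nearby fibers, and use it to embed $Y$ and the $Y_j$ in one projective space. For a linear subspace $P$ of codimension $k-1$, put $C=Y\cap P$ and $C_j=Y_j\cap P$. For almost every $P$, the intersection $C$ is transverse and misses $Z$ and the singular sets of $\cE_b$ and $G$. Moreover $\cE_b|_C$ and $G|_C$ are semistable, by Flenner's theorem \cite[Theorem 7.1.1]{HL}.

Fix such a $P$. By Faltings' theorem \cite{Fa}, there is a bundle $W$ on $C$ such that $(\cE_b\oplus G)|_C\otimes W$ has no cohomology. A fixed unitary connection on $W$ makes it a holomorphic bundle on each $C_j$. For a metric $H$ on $E_j$, let $\Box(H)=\bar\partial^*\bar\partial$ act on sections of $E_j\otimes W$ over $C_j$. By Step 1 and \eqref{Kconv}, both $\Box(H_j)$ and $\Box(K_j)$ converge smoothly, in suitable unitary gauges, to invertible operators. So their zeta-regularized determinants converge to positive numbers. Since $\det H_j=\det K_j$, the anomaly formula for the Quillen metric \cite{BGS} reads
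\[
\log\det\Box(H_j)-\log\det\Box(K_j)=c\,\rk(W)\int_{C_j}\cB(K_j,H_j),
\]
with a universal constant $c\neq0$. We conclude that for almost every $P$,
\begin{equation}\label{psi}
\psi_j(P):=\int_{Y_j\cap P}\cB(K_j,H_j)\longrightarrow\psi(P)\in\mathbb R .
\end{equation}
The number $\psi(P)$ is determined by the restrictions of $(\cE_b,K)$ and $A(\cE_b)$ to $C$, so it does not depend on the sequences. If $k=1$, the proof is complete.

\medskip\noindent{\bf Step 3: averaging over curves.}
Let $k\geq2$, and let $\omega_{FS}$ be the Fubini-Study form. If $x'$ denotes orthonormal linear forms defining $P$, the Levine form \cite{Le}
\[
g_P=\log\frac{|x'|^2}{|x|^2}\,\sum_{a=0}^{k-2}(dd^c\log|x'|^2)^a\wedge\omega_{FS}^{k-2-a}
\]
satisfies $dd^cg_P=[P]-\omega_{FS}^{k-1}$. This also holds on any submanifold transverse to $P$. With $\beta_d=\omega_{FS}/d$, we get
\[
\psi_j(P)=d^{k-1}M_{\beta_d}(K_j,H_j)+\phi_j(P),\qquad \phi_j(P)=\int_{Y_j}g_P\wedge\big(D(H_j)-D(K_j)\big).
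\]
Give the space of all $P$ its invariant probability measure. The average of $g_P$ is an invariant form, hence a multiple of $\omega_{FS}^{k-2}$. As $D(H_j)-D(K_j)$ is exact, $\phi_j$ has mean zero.

If $y$ has distance $\rho$ from $P$, then $|g_P(y)|\leq C\rho^{4-2k}(1+|\log\rho|)$. The set of $P$ within distance $\rho$ of $y$ has measure $O(\rho^{2k-2})$. So for some $\sigma>1$, the function $P\mapsto|g_P(y)|$ is bounded in $L^\sigma$, uniformly in $y$. The masses of $D(H_j)$ and $D(K_j)$ are bounded, by \eqref{fiberCW} and \eqref{Kmass}. By Minkowski's inequality, $\phi_j$ is bounded in $L^\sigma$.

Together with \eqref{psi}, this forces the constants $M_{\beta_d}(K_j,H_j)$ to be bounded. So $\psi_j$ is bounded in $L^\sigma$, and \eqref{psi} holds in $L^1$. Taking means,
\[
M_{\beta_d}(K_j,H_j)\longrightarrow M_d:=d^{1-k}\int\psi(P)\,dP .
\]

\medskip\noindent{\bf Step 4: approximation.}
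By Tian's theorem \cite{T1}, we can choose the bases so that $\beta_d=\eta'+dd^c\varphi_d$ on $Y$, with $\epsilon_d=\|\varphi_d\|_{C^2}\to0$. This choice depends only on $b$ and $\eta'$. On $Y_j$ we have $\beta_d=\eta_j'+dd^c\varphi_{d,j}$, with $\varphi_{d,j}\to\varphi_d$. By \eqref{change} and the mass bounds,
\[
\limsup_{j\to\infty}\big|M_{\eta_j'}(K_j,H_j)-M_d\big|\leq C\epsilon_d ,
\]
with $C$ independent of $d$. Hence $M_d$ converges as $d\to\infty$, and $M_{\eta_j'}(K_j,H_j)$ has the same limit.
\end{proof}

Suppose now that the $V_i$ are bundles and $t_i\to0$. For $b\in B^{ss}$, sequences as in Theorem \ref{PS} exist, because we can run the flow on the semistable bundles $(V_i)_b$. Let $\uM(b)$ be the limit in the theorem for $\eta'=\eta|_{X_b}$. Write $M_{i,b}(H)$ for the functional $M_{\eta_{t_i}}(K_i,H)$ on $(V_i)_b$.

\begin{cor}\label{uniform}
The function $\uM$ is continuous on $B^{ss}$. For every compact $\cK\subset B^{ss}$ and $\epsilon>0$, there is $\epsilon'>0$ such that for all large $i$, all $b\in\cK$, and all metrics $H$ on $(V_i)_b$,
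\[
M_{i,b}(H)\geq\uM(b)-\epsilon,\qquad\text{and}\qquad \|\Theta(H)\|\leq\epsilon'\ \Longrightarrow\ M_{i,b}(H)\leq\uM(b)+\epsilon .
\]
\end{cor}

\begin{proof}
Given $b_j\to b$, choose $i_j\geq j$ and $H_j$ with $\|\Theta(H_j)\|<1/j$ and $|M_{i_j,b_j}(H_j)-\uM(b_j)|<1/j$. Theorem \ref{PS} gives $\uM(b_j)\to\uM(b)$. If the implication failed, we would directly obtain a sequence contradicting the theorem. If the lower bound failed along a sequence, we would first run the flow until $\|\Theta\|<1/j$. This only decreases the functional, so we reach the same contradiction.
\end{proof}

\begin{cor}\label{fixedV}
Let $V_i=V$ be a fixed bundle and $b\in B^{ss}$. Then $\uM(b)=\inf_HM_\eta(K,H)$ on $X_b$. There is a measure $\lambda_b$ on $X_b$, with smooth density outside $Z_b$, such that under the hypotheses of Theorem \ref{PS}
\[
|R(H_j)|^2\eta_j^k\to\lambda_b,\qquad\text{and}\qquad A_j\to A(V_b)\ \text{ in }L^2_{loc}(X_b\setminus Z_b)\text{ modulo gauge.}
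\]
\end{cor}

\begin{proof}
For the first claim, apply the theorem to the flow on $V_b$ starting at an arbitrary metric.

If $k=1$, take $\lambda_b=0$. If $k\geq2$, apply the theorem to $\eta_j'=\eta_j+x\,dd^c\varphi$, with $\varphi$ smooth and $x$ a small real number. The right side of \eqref{change} is a polynomial in $x$ of bounded degree, so its coefficients converge. The linear coefficient shows that $\int\varphi D(H_j)\wedge\eta_j^{k-2}$ has a limit independent of the sequence. Since $k(k-1)D\wedge\eta_j^{k-2}=(|R|^2-|\Theta|^2)\eta_j^k$, this defines $\lambda_b$.

We can compute $\lambda_b$ using the flow on $V_b$. By Sibley-Wentworth \cite[Theorem 1.1]{SW}, this flow converges smoothly outside $Z_b$, so $\lambda_b$ is smooth there. Consequently $Z\subset Z_b$ in Step 1 above, and the last claim follows from \eqref{flow}.
\end{proof}

\section{Bubbling}\label{bubbling}

In this section and the next, $t=t_i\to0$. The $V_i$ are $\omega_{t_i}$-stable bundles converging algebraically to $\cE$, and $H_i$ are their HYM metrics. We write $T_i$, $e_i$ for $T_{t_i}$, $e_{t_i}$, and define smooth objects on $B^\circ$ by
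\[
u_i(b)=M_{i,b}(H_i|_{X_b}),\qquad S_i=f_*\big(D(K_i)\wedge\eta_{t_i}^{k-1}\big).
\]
The forms $S_i$ have locally bounded mass, by \eqref{Kmass}. Since $\eta_{t_i}$ is closed,
\begin{equation}\label{ddcu}
dd^cu_i=T_i-S_i .
\end{equation}

For Ricci-flat metrics, the geometry near the singular fibers is not known precisely enough to bound the excess energy by a global Chern-Weil argument. The next proposition obtains the bound locally.

\begin{prop}\label{energy}
The functions $e_i$ are bounded in $L^1_{loc}(B^{ss})$, and $u_i\to\uM$ in $L^1_{loc}(B^{ss})$.
\end{prop}

\begin{proof}
Work in a coordinate ball $U_1\Subset B^{ss}$, with concentric balls $U_\rho$. By Corollary \ref{uniform}, there are constants $C_0,C_1,\epsilon'$ such that, for large $i$, the function $v=u_i+C_0$ satisfies
\begin{equation}\label{threshold}
v\geq0,\qquad\text{and}\qquad v\leq C_1\ \text{ wherever }\|\Theta\|\leq\epsilon' .
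\end{equation}
Let $\mathcal L=\tr_{\chi_t}dd^c$. These operators are uniformly elliptic, with uniformly smooth coefficients. By \eqref{ddcu} and Lemmas \ref{leading} and \ref{trace}, there is a function $q\geq0$ with
\begin{equation}\label{Lv}
\tfrac1ke_i-q\leq\mathcal Lv\leq\tfrac3ke_i+q,\qquad \int_{U_1}q\leq C,\qquad \int_{U_1}e_i=o(1/t).
\end{equation}
Set $J(\rho)=1+\int_{U_\rho}v$.

We first claim that $tJ(3/4)\to0$. Write $v$ as the sum of a harmonic function and a Green potential vanishing on $\partial U_1$. The potential is $o(1/t)$ in $L^1$, and the harmonic function is nonnegative. By \eqref{threshold} and Lemma \ref{leading}, $v\leq C_1$ on at least half of $U_{1/2}$. So the harmonic function is $o(1/t)$ at some point of $U_{1/2}$, and the claim follows from Harnack's inequality.

Now let $\frac12\leq\rho<\rho'\leq\frac34$, and fix $1<\sigma<m/(m-1)$. Testing \eqref{Lv} against a cutoff function gives
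\begin{equation}\label{cutoff}
\int_{U_\rho}e_i\leq C(\rho'-\rho)^{-2}J(\rho').
\end{equation}
After subtracting the Green potential of $q$, which is bounded in $L^\sigma$, the function $v$ becomes subharmonic. So the mean value inequality gives
\begin{equation}\label{Lsigma}
\|v\|_{L^\sigma(U_\rho)}\leq C(\rho'-\rho)^{-2m}J(\rho').
\end{equation}
Since $\|\Theta\|^2\leq te_i$, \eqref{threshold} shows that $\{v>C_1\}\cap U_\rho$ has measure at most $Ct\int_{U_\rho}e_i$. Put $\kappa=1-1/\sigma$. By H\"older's inequality, \eqref{cutoff} and \eqref{Lsigma},
\[
J(\rho)\leq C_2+C(\rho'-\rho)^{-2m-2}J(\rho')\big(tJ(\rho')\big)^\kappa .
\]
For $J_j=J(\frac12+2^{-j-2})$ this reads $J_{j+1}\leq C_2+Ca^{j\kappa}J_j(tJ_j)^\kappa$, with a fixed $a>1$. Take $i$ so large that $2C(tJ_0)^\kappa\leq a^{-1}$. By induction, as long as $J_1,\dots,J_j$ all exceed $2C_2$, we have $J_j\leq a^{-j}J_0$. This cannot continue forever. So $J_j\leq2C_2$ for some $j$, and hence $J(1/2)\leq2C_2$.

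The estimates \eqref{cutoff} and \eqref{Lsigma} also hold on smaller balls. They now bound $e_i$ in $L^1$ and $u_i$ in $L^\sigma$ on $U_{1/4}$. By Corollary \ref{uniform} and Lemma \ref{leading}, $u_i\to\uM$ in measure. With the $L^\sigma$ bound, this gives convergence in $L^1$.
\end{proof}

For the rest of the section $B$ is a curve. Fix $b\in B^\circ$ and a coordinate $w$ centered at $b$. We use the cutoff functions $\zeta_\rho=\zeta(\log|w|/\log\rho)$, where $0\leq\zeta\leq1$ vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Thus $\zeta_\rho=1$ for $|w|\leq\rho^2$, and $\zeta_\rho=0$ for $|w|\geq\rho$. Moreover $\int|dd^c\zeta_\rho|\to0$ as $\rho\to0$. If $B^{ss}\neq\emptyset$, then for small $\rho$ the form $dd^c\zeta_\rho$ is supported in $B^{ss}$. So \eqref{ddcu} and Proposition \ref{energy} give
\begin{equation}\label{massformula}
\lim_{i\to\infty}\int\zeta_\rho(T_i-S_i)=\int\uM\,dd^c\zeta_\rho .
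\end{equation}

\begin{prop}\label{noatom}
If $b\in B^{ss}$, then $\displaystyle\lim_{\rho\to0}\limsup_{i\to\infty}\int_{|w|<\rho}e_i\,\chi=0$.
\end{prop}

\begin{proof}
By Lemma \ref{trace}, $e_i\chi_t\leq kT_i+C\chi_t$ near $b$. Since $\uM$ is bounded near $b$, the right side of \eqref{massformula} tends to zero with $\rho$. It remains to see that the mass of $S_i$ does not concentrate at $b$.

By \eqref{Kmass}, it suffices to show that any weak limit of $(\gamma_i^*\omega_G)^2$ has no mass on $X_b$. Such a limit is a closed positive current of bidimension $(k-1,k-1)$, and it is smooth outside $\Sing\cE$. The set $\Sing\cE\cap X_b$ has dimension at most $k-2$, and a current of this kind has no mass on such a set.
\end{proof}

Now let $V_i=V$ be fixed, and suppose that $V_b$ is unstable. We recall Langton's construction \cite{Lan}; see \cite[Theorem 5.1]{La2} for non-constant families. Start with $V^0=V$. If $V^j_b$ is unstable, let $Q_j$ be its quotient by the maximal destabilizing subsheaf, and put $V^{j+1}=\ker(V^j\to Q_j)$. The process ends with a sheaf $V'\subset V$, equal to $V$ outside $X_b$, such that $V'_b$ is torsion free and semistable. Each $V^j$ is reflexive, being the kernel of a map from a reflexive sheaf to a pure sheaf of codimension one.

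The normal bundle of $X_b$ is trivial. So each step subtracts $\rk(Q_j)[X_b]$ from $c_1$, and subtracts the push-forward of $c_1(Q_j)$ from $\mathrm{ch}_2$. Since $\Delta=c_1^2/r-2\,\mathrm{ch}_2$, we obtain
\begin{equation}\label{nu}
\big(\Delta(V)-\Delta(V')\big)L^{k-1}=2\sum_j\rk(Q_j)\big(\mu(V_b)-\mu(Q_j)\big)=\nu_b>0 .
\end{equation}

\begin{prop}\label{atom}
In this situation, $\displaystyle\lim_{\rho\to0}\lim_{i\to\infty}\int\zeta_\rho T_i=\nu_b$.
\end{prop}

\begin{proof}
Here $S_i$ converges smoothly. By \eqref{massformula}, we must show that $\int\uM\,dd^c\zeta_\rho\to\nu_b$.

Choose a presentation of $V'$, and let $K'$ be the associated quotient metric. It is a smooth metric on $V$ outside $X_b$. On a fiber $X_w$ with $w\neq0$ small, Corollary \ref{fixedV} gives
\[
\uM(w)=M_\eta(K,K')+\inf_HM_\eta(K',H).
\]
Apply Theorem \ref{PS} to the constant sequence $V'$, for which $b$ is a semistable point, along fibers $w_j\neq0$ tending to $b$. The infimum on each of these fibers is approached along the flow. So the last term is bounded as $w\to0$. By \eqref{change} and \eqref{Kmass}, replacing $\eta$ by $\omega_X$ in the first term also changes it by a bounded amount. Thus $\uM-g$ is bounded near $b$, where
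\[
g=f_*\big(\cB(K,K')\wedge\omega_X^{k-1}\big).
\]
This is a current on all of $B\setminus\{b\}$, including the images of the singular fibers. Since $1-\zeta_\rho$ has compact support in $B\setminus\{b\}$,
\[
\int g\,dd^c\zeta_\rho=\int_X(1-\zeta_\rho\circ f)\big(D(K)-D(K')\big)\wedge\omega_X^{k-1}.
\]
On a resolution of the rational map defined by $V'$, the form $D(K')$ extends smoothly and represents $\Delta$ of a vector bundle. The push-forward of this class agrees with $\Delta(V')$ outside $\Sing V'$. That set has codimension at least three, so the two classes are equal. Hence the integral converges to $(\Delta(V)-\Delta(V'))L^{k-1}$ as $\rho\to0$, and we conclude by \eqref{nu}.
\end{proof}

\section{Convergence}\label{convergence}

We keep the assumptions stated at the start of Section \ref{bubbling}, and first consider the restriction to a fiber.

\begin{prop}\label{fiberconv}
Let $B$ be a curve and $b\in B^{ss}$. Then $\Xi_i|_{X_b}$ converges in the sense of Uhlenbeck to $A(\cE_b)$. If $V_i=V$ is fixed, the convergence is smooth outside $Z_b$.
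\end{prop}

\begin{proof}
Pass to the dilated coordinate $w=\sqrt t\,z$ of Section \ref{metrics}. The projective connections are Yang-Mills for the metrics $t^{-1}\omega_t$, which converge to a product metric on $\mathbb C\times X_b$. Their energy density is $(1+o(1))(|R_F|^2+2t|R_M|^2+t^2|R_B|^2)$. Recall that $t|R_B|\leq C|\Theta|$. For each fixed $\rho$, Proposition \ref{noatom} therefore gives
\begin{equation}\label{dilated}
\int_{|z|<\rho}\big(\|\Theta\|^2+t\|R_M\|^2+t^2\|R_B\|^2\big)|dz|^2\leq C\int_{|w|<\rho\sqrt t}e_i\,|dw|^2\to0 .
\end{equation}
By \eqref{fiberCW}, the energy is locally bounded.

Pass to a subsequence along which $D(H_i)$ converges to a closed current $\mathbf D$ on $\mathbb C\times X_b$. By \eqref{dilated}, the contraction of $\mathbf D$ with any vector tangent to $\mathbb C$ vanishes. By Cartan's formula, $\mathbf D$ is invariant under translations of $\mathbb C$. The energy measures are constant multiples of $D(H_i)\wedge(t^{-1}\omega_t)^{n-2}$, so their limit $\lambda$ is also invariant.

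By the compactness theorem of Uhlenbeck and Nakajima \cite{Na}, \cite[Sections 2 and 3]{T2}, a further subsequence converges smoothly, modulo gauge, outside the set where the $(2n-4)$-dimensional density of $\lambda$ is positive. This set is closed and has locally finite $(2n-4)$-measure. By invariance it has the form $\mathbb C\times Z$, where $Z$ has finite $(2k-4)$-measure. If $k=1$, then $\lambda=0$ and $Z$ is empty. In particular, the connections converge smoothly on $\{0\}\times(X_b\setminus Z)$. The limit there is HYM by \eqref{dilated}, and has finite energy because $\lambda$ is invariant. By Lemma \ref{identify}, it is $A(\cE_b)$.

Suppose finally that $V_i=V$. By Corollary \ref{fixedV}, the energy measure of a fiber over $|z|<\rho$ is close to $\lambda_b$ whenever $i$ is large and $\|\Theta\|$ is small on that fiber. By \eqref{dilated} and \eqref{fiberCW}, the remaining fibers have area and total energy tending to zero. So $\lambda$ is a multiple of the product of Lebesgue measure with $\lambda_b$, and hence $Z\subset Z_b$.
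\end{proof}

Next we consider the total space, over a base of any dimension. Let $B^s\subset B^{ss}$ be the Zariski open set where $\cE_b$ is locally free and stable. Over $B^s$, let $H_\infty$ be the metric on $\cE$ which is HYM on each fiber with respect to $\eta$.

\begin{prop}\label{stable}
Over compact subsets of $B^s$, $(V_i,\bar\partial,H_i)$ converges smoothly to $(\cE,\bar\partial,H_\infty)$.
\end{prop}

\begin{proof}
We work over a small ball $U\Subset B^s$, which we shrink finitely many times.

We first construct approximate solutions. A stable bundle is simple, so at a fiberwise HYM metric the linearization of $\Theta$ is invertible on trace free Hermitian endomorphisms. By \eqref{Kconv} and the implicit function theorem, $V_i$ has a metric $K^{0}$ which is fiberwise HYM for $\eta_t$, and $K^{0}\to H_\infty$ smoothly as $i\to\infty$. For a trace free Hermitian $x$, let $\hat\Theta(x)$ and $\hat R_B(x)$ be the curvature components of $K^0e^x$, conjugated by $e^{x/2}$ so as to be Hermitian for $K^0$. Put $x_0=0$, and solve on each fiber
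\[
\hat\Theta(x_{l+1})=-t\,\tr_{f^*\chi_t+t\eta_B}\hat R_B(x_l).
\]
By the implicit function theorem and induction, $x_{l+1}-x_l=O(t^{l+1})$ in every $C^j(X_U)$. So for each fixed $l$, the metrics $K^l=K^0e^{x_l}$ converge smoothly to $H_\infty$, and $\Lambda_{\omega_t}R(K^l)=O(t^l)$.

Next write $H_i=K^0e^{s}$. On each fiber, Donaldson's formula \cite[Lemma 24]{D2} expresses $M_{\eta_t}(K^0,H_i)$ as a constant times
\[
\int\sum_{a,a'}\Psi(s_a-s_{a'})\,|(\bar\partial s)_{aa'}|^2,\qquad \Psi(y)=\frac{e^y-y-1}{y^2}\geq\frac c{1+|y|},
\]
where the $s_a$ are the eigenvalues of $s$. The connections of $K^0$ on the fibers form a precompact family with irreducible limits, so they satisfy uniform Poincar\'e inequalities for trace free endomorphisms. By Cauchy-Schwarz,
\[
\|s\|_{L^1(X_b)}^2\leq C\,M_{\eta_t}(K^0,H_i)\big(1+\|s\|_{L^1(X_b)}\big).
\]
Now $M_{\eta_t}(K^0,H_i)=u_i-M_{i,b}(K^0)$, which tends to zero in $L^1(U)$ by Proposition \ref{energy} and Corollary \ref{uniform}. Hence $s\to0$ in $L^1(X_U)$.

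Fix $l\geq1$, and redefine $s$ by $H_i=K^le^s$. We still have $s\to0$ in $L^1$. By \cite[Lemma 3.1]{Si}, the nonnegative function $\log(r^{-1}\tr e^s)$ has $\omega_t$-Laplacian at least $-Ct^l$. Moser iteration applies with uniform constants. Indeed, $t^{-k}\omega_t^n$ is comparable to a fixed volume form, the $\omega_t$-gradient dominates the $\omega_X$-gradient, and cutoff functions from the base have bounded $\omega_t$-gradient. So $s\to0$ uniformly.

For bounded $s$, the identity \cite[Proposition A.6]{JW} gives
\[
\Lambda_{\omega_t}dd^c|s|^2\geq c|\nabla s|_{\omega_t}^2-Ct^l|s| .
\]
On each fiber, $\|\nabla s\|^2_{\omega_t}\geq ct^{-1}\|s\|^2$. Integrating against a cutoff function from the base, we get for $U'\Subset U$
\[
\|s\|^2_{L^2(X_{U'})}\leq Ct\|s\|^2_{L^2(X_U)}+Ct^{2l+1}.
\]
Repeating this finitely many times gives $\|s\|_{L^2}=O(t^l)$ on a smaller ball.

Finally, for $t^{-1}\omega_t$ the geometry and the curvature of $K^l$ are bounded to all orders. The interior estimates for HYM metrics with a $C^0$ bound \cite[Proposition 1]{BS}, \cite[Theorem C.1]{JW} then bound all derivatives of $s$ in this metric. In fixed coordinates this says $\|s\|_{C^j}=O(t^{-j/2})$ for every $j$, with an exponent independent of $l$. Given $j$, interpolation with the $L^2$ bound shows that $s\to0$ in $C^j$, once $l$ is large enough.
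\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We apply the results above to $V_i=V$ and an arbitrary sequence $t_i\to0$. The limits do not depend on the sequence, so they hold as $t\to0$. Part (1) is Proposition \ref{fiberconv}, and part (2) is the second claim of Lemma \ref{identify}.

For part (3), $B^\circ\setminus B^{ss}$ is finite by Lemma \ref{walls}. On $B^{ss}$, \eqref{ddcu} and Proposition \ref{energy} give
\begin{equation}\label{Tinfty}
T_t\to T_\infty=f_*\big(D(K)\wedge\eta^{k-1}\big)+dd^c\uM .
\end{equation}
Locally on $B^\circ$ we have $T_t\geq-C\chi$, by Lemma \ref{trace}. So this is convergence of measures, and $T_\infty$ has no atoms because $\uM$ is continuous. By Proposition \ref{atom}, the mass of $T_t$ is bounded near an unstable fiber, and every limit has mass exactly $\nu_b$ at $b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sequences} and Corollary \ref{K3}]
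Choose the subsequence and $\cE$ by Lemma \ref{walls}, put $S=B\setminus B^{ss}$, and apply Propositions \ref{fiberconv} and \ref{stable}. This proves the theorem.

For the corollary, irreducible HYM connections define stable bundles. Reflexive sheaves on a smooth surface are locally free, so each $A(\cE_b)$ is smooth. If $A(\cE_b)$ is irreducible and has the full charge, then $\cE_b$ is stable and has the same $c_2$ as its double dual, so it is locally free. Then $B^s$ is nonempty, and its complement is finite. Over $B^s$ the limit is the holomorphic family $\cE$ with its fiberwise HYM metric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{anybase}]
The set $B^{ss}$ is nonempty by Lemma \ref{walls}. Formula \eqref{Tinfty} holds for any $m$, and $\uM$ is continuous, which gives (1). By Proposition \ref{energy}, $\int_\cK\|\Theta\|^2\leq Ct$ for compact $\cK\subset B^{ss}$. If $\sum t_i<\infty$, it follows that $\|\Theta(H_{t_i})\|\to0$ on almost every fiber, and (2) follows from Corollary \ref{fixedV}. Part (3) is Proposition \ref{stable}.
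\end{proof}

\end{document}
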